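# Six Operations for D-modules on Rigid Analytic Spaces: Existence and Classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a complete discretely valued field of mixed characteristic. We construct categories of coadmissible $\widehat{\mathcal D}$-modules on smooth rigid spaces which are stable under all six operations, one for each group of non-Liouville exponents. Conversely, we show that every such theory which contains the exponential module, and whose objects are generically connections, consists of completions of holonomic modules over differential operators of finite order. The main step is a theorem removing essential singularities of $p$-adic connections in any dimension. We also show that Bode's holonomic modules are not stable under tensor products.

## 1. Introduction

Let $K$ be a complete discretely valued field of mixed characteristic $(0,p)$, and let $X$ be a smooth rigid $K$-space. We write $\mathcal D_X$ for the differential operators of finite order, and $\widehat{\mathcal D}_X$ for the Ardakov–Wadsley sheaf of operators of infinite order [AW]. In [PV], Peña Vázquez studies the Hochschild cohomology of $\widehat{\mathcal D}_X$ through de Rham cohomology, and proves Van den Bergh duality for arbitrary bimodules. The calculations take place along the diagonal of $X\times X$. For the bimodule attached to two modules, restriction to the diagonal is their tensor product, and this need not be coadmissible. Thus, passing to general coefficients leads to a basic problem of the subject: finding a class of coadmissible modules stable under the six operations.

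The modules of minimal dimension do not form such a class [ABW]. Bode [Bo2] defined holonomic $\widehat{\mathcal D}$-modules and proved their stability under five operations, leaving the tensor product open. The goal of this paper is to construct classes stable under all six, and to determine how large they can be.

**Definition.** A *six-functor theory* $\mathcal H$ over $K$ assigns a class $\mathcal H(X)$ of coadmissible $\widehat{\mathcal D}_X$-modules to every smooth rigid space $X$ over every complete discretely valued extension of $K$, subject to the following conditions:

* **(T1)** $\mathcal H(X)$ contains $\mathcal O_X$ and is closed under isomorphisms, kernels, cokernels and extensions. On the unit disc it contains $j_*(\mathcal Oe^{1/x})$, where $j$ is the inclusion of the punctured disc.
* **(T2)** Bounded complexes with cohomology in $\mathcal H$ are preserved by the duality $\mathbb D$, tensor products, inverse images $f^!$, projective direct images $f_+$, the functors $Rj_*j^{-1}$ for Zariski open immersions $j$, and extension of the base field.
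* **(T3)** Every object of $\mathcal H(X)$ is an integrable connection outside a nowhere dense closed analytic subset.

The remaining operations $f^+$ and $f_!$ are obtained by conjugating with $\mathbb D$.

We call $\lambda\in\overline K$ *non-Liouville* if there is $c>0$ such that $|\lambda-m|\ge c^{|m|}$ for all integers $m\ne0,\lambda$. In other words, $\pm\lambda$ are of positive type. An *exponent group* is a Galois-stable $\mathbb Q$-subspace $\Sigma\subset\overline K$ which contains $\mathbb Q$ and consists of non-Liouville numbers. Examples are $\mathbb Q$ and $\overline{\mathbb Q}$. Let $\operatorname{Hol}_\Sigma(X)$ be the category of holonomic $\mathcal D_X$-modules whose formal exponents along all curves lie in $\Sigma$. Irregular singularities are allowed.

**Theorem A.** *The completion $M\mapsto\widehat M=\widehat{\mathcal D}_X\otimes_{\mathcal D_X}M$ is exact and fully faithful on $\operatorname{Hol}_\Sigma(X)$, and commutes with the operations in* (T2). *Its essential image $\mathcal H_\Sigma$ is a six-functor theory.*

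*Proof.* This is Theorem 3.4. ∎

Our main result is the converse.

**Theorem B.** *For every six-functor theory $\mathcal H$ there is an exponent group $\Sigma$ with the following property. On every smooth $K$-space $X$, each object of $\mathcal H(X)$ is the completion of a unique object of $\operatorname{Hol}_\Sigma(X)$.*

*Proof.* This is Theorem 7.1. ∎

Hence a coadmissible module belongs to some six-functor theory if and only if it is the completion of a holonomic $\mathcal D$-module with exponents in an exponent group. In particular, it is weakly holonomic and has a Lagrangian characteristic variety.

Operators of finite order do not appear in the axioms, so the proof has to remove essential singularities. This is done by the following criterion.

**Theorem C.** *Let $Z\subset X$ be a strict normal crossings divisor, and let $E$ be an integrable connection on $X\setminus Z$. Assume:*

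$(*)$ *For every complete discretely valued extension $L/K$ there is an exponent group $\Sigma_L\subset\overline L$ such that the pullback of $E$ to any disc in $X_L$, meeting $Z$ only at its origin, is meromorphic with exponents in $\Sigma_L$.*

*Then $E$ extends to a meromorphic connection on $X$.*

*Proof.* This is Theorem 6.7. ∎

Finally, we settle the problem left open in [Bo2].

**Corollary D.** *All objects of $\mathcal H_\Sigma$ are holonomic in Bode's sense. However, there are two holonomic modules on the unit disc whose tensor product is not holonomic.*

*Proof.* This is Corollary 7.2. ∎

Thus Bode's category is strictly larger than any six-functor theory, and we do not classify all of its objects. The exponential module in (T1) and the condition (T3) are both used in the proof of Theorem B.

### Related work

For meromorphic connections, the estimate in Proposition 3.3 is due to Bitoun and Bode [BB]. Bode and Wiersig [BW] proved holonomicity for direct images of Gauss–Manin connections, and Reichardt [Re] studied finite length. Sarrazola-Alzate [SA] used sums of exponents to show that the larger class of $0$-holonomic modules is not stable under exterior products, leaving the holonomic case open. Theorem B may be compared with the theorem of Kashiwara and Kawai [KK] on holonomic systems of infinite order over $\mathbb C$.

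We use the resolution of turning points, due to Mochizuki and Kedlaya, in the form given in [Ke2]. It does not apply to the connections in Theorem C, which have no formal completion along $Z$ a priori.

Several of our techniques have older models. Chapter 4 draws on the lattice and decomposition arguments of [Ke1], and Step 1 of Theorem 5.2 on Robba's index theory. The projectors in Lemma 6.3 follow [Ke3]. Proposition 6.5 is inspired by Kato's treatment of ramification on surfaces [Ka], and Proposition 6.6 adapts a classical method for extending complex analytic sheaves [Si].

### Structure of the paper

Chapter 2 collects background, and Chapter 3 proves Theorem A. Chapter 4 develops the spectral theory of connections with essential singularities. We apply it to the punctured disc in Chapter 5, and to Theorem C in Chapter 6. Chapter 7 contains the classification.

### Notation and conventions

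We fix a uniformizer $\pi$ of $K$. Connections are integrable, and $n$ denotes their rank. We write $\Delta$ for the closed unit disc, $\Delta^*$ for the punctured disc, $C_r$ for the circle $|x|=r$, and $\theta=x\partial_x$. Smaller discs are identified with $\Delta$ by rescaling. A *disc in $X$* is a morphism to $X$ from $\Delta$ over a finite extension of the base field. Spaces over such an extension are regarded as spaces over the base field.

Points of affinoids are Berkovich points, unless called classical. The residue fields at the Shilov points of an affinoid are finite extensions of one Gauss field, so they are discretely valued. The letter $\rho$ denotes spectral radius.

## 2. Background

We recall the facts on meromorphic connections and $\mathcal D$-modules needed below.

### 2.1. Meromorphic connections

If $\lambda$ is non-Liouville, there is $c>0$ such that
$$\prod_{1\le m\le l,\ m\ne\lambda}|\lambda-m|\ge c^{\,l}\qquad\text{for all }l.\tag{2.1}$$
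Indeed, if $m_0$ is the index closest to $\lambda$, then $|\lambda-m|\ge|m-m_0|$ for the other indices, and $|l!|\ge|p|^l$.

By Turrittin's theorem, a formal connection in one variable becomes an iterated extension of modules $e^\phi x^\lambda$ after a finite field extension and the substitution $x\mapsto x^{n!}$. Its *exponents* are the numbers $\lambda/n!$, taken modulo $\mathbb Q$.

**Lemma 2.1** (Clark, Baldassarri; see [Ba]). *Let $M$ be a meromorphic connection on $(\Delta_L,0)$ with exponents in an exponent group. After extending $L$ finitely, substituting $x\mapsto x^{n!}$ and shrinking the disc, $M$ has a basis in which*
$$\nabla_\theta=\theta+\theta\Phi+A.\tag{2.2}$$
*Here $\Phi$ is diagonal with entries $\phi_i\in x^{-1}L[x^{-1}]$, and $A$ is a constant matrix commuting with $\Phi$, whose eigenvalues do not differ by non-zero integers. Horizontal maps over $\Delta^*$ between two such modules are meromorphic.*

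*Proof.* Such a basis exists formally. It is a formal horizontal section of a meromorphic connection with non-Liouville exponents. Using a cyclic vector, we need the convergence of a solution $\sum u_mx^m$ of an equation $\sum_kx^kP_k(\theta)u=0$, where $P_0$ has non-Liouville roots and $|P_k(m)|\le C^{k+1}$. The recursion for $u_m$ and (2.1) give an exponential bound for $|u_m|$.

The Hom of two modules (2.2) is again a sum of blocks $\theta+\theta\phi+A$. If $\phi\ne0$, the term $\theta\phi$ dominates near the origin, so there are no horizontal sections. If $\phi=0$, the equation $(m+A)v_m=0$ has non-zero solutions for only finitely many $m$. ∎

A *pair* $(X,Z)$ is a smooth space with a strict normal crossings divisor. By [Ki, Satz 1.18], it is admissibly covered by *charts* $S\times\Delta^k$ with $Z=\{x_1\cdots x_k=0\}$ and $S$ smooth affinoid. We may shrink the discs, at the cost of adding charts with smaller $k$.

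A *meromorphic connection* is a coherent $\mathcal O_X(*Z)$-module with connection. It has formal exponents at the generic point of each component of $Z$. We call it *non-Liouville* if, for each component, these lie in an exponent group.

Fix a Galois-stable set of representatives of $\overline K/\mathbb Z$ containing $0$. Every meromorphic connection, with poles along any divisor, then has a *canonical lattice* [Ma]. This is the reflexive coherent lattice which is the Deligne–Malgrange lattice at the generic points of the divisor. Its formation commutes with étale localization.

**Lemma 2.2.** *Horizontal maps over $X\setminus Z$ between non-Liouville meromorphic connections are meromorphic. Hence a connection on $X\setminus Z$ has at most one non-Liouville meromorphic extension. Its existence may be checked étale locally, on a Kummer cover of a chart, or on a projective modification of pairs which is an isomorphism over $X\setminus Z$.*

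*Proof.* Consider a function on $S\times(\Delta^*)^k$. Its Laurent expansion shows that it is meromorphic once it is so in each variable, at the Shilov points of the remaining factor $S\times C_1^{k-1}$. Thus the first assertion follows from Lemma 2.1. By uniqueness, the canonical lattices carry descent data for étale and Kummer covers. For a modification, take the direct image of the canonical lattice. ∎

**Theorem 2.3** ([Ke2]). *Let $X$ be projective over an affinoid. Every meromorphic connection on $(X,Z)$ acquires a good formal structure on a projective modification of pairs which is an isomorphism over $X\setminus Z$.*

We use two standard properties of good formal structures.

* **(G1)** After a finite field extension and a Kummer cover, the formal completion at a classical point is an iterated extension of rank one meromorphic connections. In suitable formal coordinates, each has the form $x^ae^{x^{-m}}$ with $a\in\overline K^k$ and $m\in\mathbb N^k$.
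* **(G2)** The exponents along a component of $Z$ are those on any transversal disc through a smooth point of $Z$ on it. Modulo $\mathbb Q$, the exponents on an arbitrary disc, over any extension of $K$, are $\mathbb Q$-linear combinations of these.

### 2.2. Holonomic modules and completion

Mebkhout and Narváez-Macarro [MN] proved that holonomic $\mathcal D$-modules on smooth affinoids have $b$-functions and are stable under localization. The usual arguments [HTT] then give the following facts.

**(D1)** Bounded holonomic complexes are stable under $f^!$, tensor products, $\mathbb D$, localization and projective $f_+$. Kashiwara's equivalence, base change, the projection formula and $\mathbb Df_+=f_+\mathbb D$ hold. Holonomic modules on affinoids have finite length.

**(D2)** Let $X$ be projective over an affinoid, and let $M$ be a holonomic complex with support $W$. For a sufficiently large nowhere dense closed $W'\subset W$, there are a resolution $g:Y\to W$ and a triangle
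$$R\Gamma_{[W']}M\to M\to g_+\big(g^!M(*Z)\big),\qquad Z=g^{-1}(W').$$
The cohomology of $g^!M(*Z)$ consists of meromorphic connections $E$, which have good formal structure if $g$ is chosen as in Theorem 2.3. By induction on $\dim W$, the complex $M$ is built from complexes $g_+E$.

Since $E$ has a canonical lattice, holonomic modules on such an $X$ are iterated extensions of modules with global good filtrations. This is why (D1) needs no filtration hypothesis.

Completion is exact and faithful, and it sends coherent $\mathcal D$-modules to coadmissible modules [ABW]. We use the operations on $\widehat{\mathcal D}$-modules defined in [Bo1], and the following facts from [Bo2, Sections 2–3]:

* Kashiwara's equivalence and biduality hold for $\mathcal C$-complexes.
* Let $i$ be the inclusion of a smooth closed subspace with complement $j$. If $\mathcal M$ and $Rj_*j^{-1}\mathcal M$ are $\mathcal C$-complexes, there is a triangle $i_+i^!\mathcal M\to\mathcal M\to Rj_*j^{-1}\mathcal M$.

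Finally, $j_*(\mathcal Ox^\lambda)$ is coadmissible on $\Delta$ if and only if $\lambda$ is of positive type [BB, Theorem 5.2].

## 3. Existence of six-functor theories

Fix an exponent group $\Sigma$. We first show that the operations preserve the exponents, and then compare them with their completed versions.

### 3.1. Stability of the exponents

Let $\mathrm D_\Sigma(X)$ consist of the bounded holonomic complexes $M$ such that, for every disc $\gamma$ in $X$, the formal connections defined at the origin by the $H^i(\gamma^!M)$ have exponents in $\Sigma$. The modules in $\mathrm D_\Sigma(X)$ form $\operatorname{Hol}_\Sigma(X)$.

This category is triangulated. It is stable under summands, inverse images, tensor products and localization, as each of these can be checked on discs. In particular, for $M\in\mathrm D_\Sigma$ the connections in (D2) have exponents in $\Sigma$.

We call a holonomic complex *clean along $f$* if the function $f$ is invertible on it and on its dual. This property passes to cones, summands and projective direct images. It can be checked on formal completions at classical points.

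**Lemma 3.1.** *If $M\in\mathrm D_\Sigma(X)$ and $\lambda\in K\setminus\Sigma$, then $M[1/f]f^\lambda$ is clean along $f$.*

*Proof.* By (D2), we may assume that $M$ is a meromorphic connection with good formal structure, and that the divisor of $f$ lies in $Z$. A connection is a summand of the direct image of its pullback along a Kummer cover. Thus (G1) reduces us to $M=x^ae^{x^{-m}}$, with $a_i\in\Sigma$, and $f=x^d$.

This module is the exterior product of a module $P$ in the variables with $m_i>0$, of one-variable modules $x_i^{a_i}$, and of a trivial module. For $m_i>0$ we have
$$(x_i\partial_i-b_i)\,x^be^{x^{-m}}=-m_i\,x^{b-m}e^{x^{-m}}.$$
Hence every monomial generates $P$, whatever $a$ is. So $P$ has no non-zero submodule or quotient supported on the divisor. It is therefore simple, and $\mathbb DP$ is the dual meromorphic connection.

Twisting by $f^\lambda$ replaces $a_i$ by $a_i+d_i\lambda$, which is not an integer when $d_i>0$. The corresponding one-variable factors are then clean as well. ∎

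**Proposition 3.2.** *The category $\mathrm D_\Sigma$ is stable under projective direct images, duality and extension of the base field. Every subquotient of a cohomology module of an object of $\mathrm D_\Sigma$ lies in $\operatorname{Hol}_\Sigma$.*

*Proof.* *Direct images.* By base change, it suffices to treat $g:\mathbb P^d\times\Delta\to\Delta$. Suppose that $g_+M$ has an exponent outside $\Sigma$ at the origin. After a further base change, some $H^i(g_+M)$ has a formal constituent $e^\phi x^\mu$ with $\mu\in K\setminus\Sigma$. By Lemma 3.1 and the projection formula, $(g_+M)[1/x]e^{-\phi}x^{-\mu}$ is clean. But the formal completion of its $i$-th cohomology has the quotient $K((x))$, and hence a non-zero quotient supported at $0$. This is a contradiction.

*Duality.* By (D2) and the stability under direct images, we reduce as in Lemma 3.1 to the formal modules $x^ae^{x^{-m}}$. By that proof, the dual is an iterated extension of exterior products of $\mathbb DP$ with one-variable modules $x_i^{-a_i}$, $\mathcal O$ and $\delta_0$. These have exponents in $\Sigma$ on every disc.

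*Base field extension.* This follows from (D2), (G2) and the stability under direct images.

*Subquotients.* Let $X$ be affinoid, and argue by induction on the dimension of the support. By (D2) it suffices to treat $g_+E$, where $E$ is a simple meromorphic connection and $W'$ is cut out by a function. Then $g_+E$ is a module. The cone of $\mathbb Dg_+E^\vee\to g_+E$ lies in $\mathrm D_\Sigma$ and is supported on $W'$. By induction, all composition factors of the kernel and cokernel lie in $\operatorname{Hol}_\Sigma$. Hence so does the image, which is simple. ∎

### 3.2. Comparison of the operations

**Proposition 3.3.** *Let $M\in\operatorname{Hol}_\Sigma(X)$, and let $j$ be the inclusion of $\{f\ne0\}$. Then $\widehat{M[1/f]}\cong Rj_*j^{-1}\widehat M$.*

*Proof.* We may assume that $X=\operatorname{Sp}A$ has coordinates, with $f$ and the $\partial_i$ of norm at most one. Put $D=\mathcal D(X)$ and $N=M[1/f]$, and choose generators $u_i$ of $N$ over $D$. Let $N_k=\sum_iD[s]f^{s+k}u_i$, and let $b(s)$ be the minimal polynomial of $s$ on $N_0/N_1$.

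We claim that the roots of $b$ lie in $\Sigma$. Otherwise, after extending $K$, choose a root $\lambda\notin\Sigma$ such that no $\lambda-k$ with $k\ge1$ is a root. Then $s-\lambda$ is bijective on every $N_{-k}/N_0$, so $N_0/(s-\lambda)N_0=Nf^\lambda$. This module has the non-zero $f$-power torsion quotient $N_0/(N_1+(s-\lambda)N_0)$, contradicting Lemma 3.1.

Let $D_l=A\langle\pi^l\partial\rangle$. Evaluate the functional equations
$$b(s)f^su_i=\sum_{i'}P_{ii'}(s)f^{s+1}u_{i'}$$
successively at the large negative integers. By (2.1), there is a constant $C_l$ such that the norm of $f^{-k}u_i$ in $D_l\otimes_DN$ is $O(C_l^k)$.

Let $D'_m$ be the analogue of $D_m$ on $\{|f|\ge|\pi|^m\}$. As a left $D_m$-module it is $D_m\langle t\rangle/D_m\langle t\rangle(ft-\pi^m)$. For $m\gg l$, the rule
$$\Big(\sum_kP_kt^k\Big)\otimes u_i\longmapsto\sum_kP_k\otimes\pi^{mk}f^{-k}u_i$$
converges. It respects the relations among the $u_i$, because $D[1/f]$ is dense in $D'_m$. So it defines a continuous map $D'_m\otimes_DN\to D_l\otimes_DN$ which is the identity on $N$.

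As $N$ is dense on both sides, the systems $(D_l\otimes_DN)$ and $(D'_l\otimes_DN)$ are pro-isomorphic. Their derived limits are $\widehat N(X)$ and $R\Gamma(\{f\neq0\},\widehat M)$. The same argument applies to every affinoid subdomain. ∎

**Theorem 3.4.** *For every operation $\Psi$ in* (T2), *applied to objects of $\operatorname{Hol}_\Sigma$, the natural maps $\widehat{H^i\Psi M}\to H^i\Psi\widehat M$ are isomorphisms. Completion is fully faithful on $\operatorname{Hol}_\Sigma$, and its essential image $\mathcal H_\Sigma$ is a six-functor theory.*

*Proof.* Duality, smooth inverse images, exterior products, closed direct images and base field extensions commute with completion on the module $\mathcal D$. By local finite projective resolutions, they do so on all coherent modules.

On $\mathbb P^d\times X$, a module with a good filtration has a left resolution by finite sums of modules $\mathcal D\otimes\mathcal O(-k)$. In both theories, the direct images of these are free on the same cohomology groups of $\mathbb P^d$. Together with (D2), this handles projective direct images.

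Proposition 3.3 and Mayer–Vietoris handle $Rj_*j^{-1}$. The localization triangle and Kashiwara's equivalence then handle $i^!$ for closed immersions. Arbitrary inverse images follow by using graphs, and tensor products by using the diagonal.

Now let $X=\operatorname{Sp}A$ have coordinates, and let $P$ and $P'$ be finite projective resolutions of $M,N\in\operatorname{Hol}_\Sigma(X)$. By the result for tensor products, the map
$$P\otimes_AP'\to\widehat P\,\widehat\otimes_A\widehat{P'}\tag{3.1}$$
induces on each cohomology module the completion map $H\to\widehat H$.

Let $\Omega$ be the right module of top forms. The Koszul complex of the $\partial_i$ shows that $\Omega\otimes^{\mathbb L}_D\widehat D=\Omega$. Hence (3.1) becomes a quasi-isomorphism after applying $\Omega\otimes^{\mathbb L}_D-$. Every element of $\widehat D\widehat\otimes_A\widehat D$ is uniquely a sum $\sum\partial^\alpha\cdot(1\otimes Q_\alpha)$ with rapidly decreasing $Q_\alpha\in\widehat D$. So the same Koszul complex gives $\Omega\otimes_D^{\mathbb L}(\widehat D\widehat\otimes_A\widehat D)=\widehat D$. We conclude that
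$$(\Omega\otimes_AM)\otimes^{\mathbb L}_DN\cong(\Omega\otimes_AM)\otimes^{\mathbb L}_D\widehat N.$$
Replacing $M$ by $\mathbb DM$ and using flatness, we obtain
$$\operatorname{Ext}^i_D(M,N)=\operatorname{Ext}^i_{\widehat D}(\widehat M,\widehat N).$$

The case $i=0$ gives full faithfulness, so membership in $\mathcal H_\Sigma$ is local. The cases $i=0,1$ and Proposition 3.2 give closure under kernels, cokernels and extensions. Truncation now extends the stability from modules to bounded complexes, proving (T2). The exponential module belongs to $\mathcal H_\Sigma$ by Proposition 3.3. Finally, (T3) holds for holonomic $\mathcal D$-modules, and completion does not change an integrable connection. ∎

## 4. Spectral theory on punctured discs

A connection with an essential singularity has no formal decomposition to start from. In this chapter we show that a bound on spectral radii suffices to define its leading terms, and to split it accordingly.

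Let $V$ be a smooth affinoid, possibly a point, and let $E$ be a connection on $V\times\Delta^*$. We use two elementary principles.

*Maximum principle.* The sections of $E$ on $V\times\{r'\le|x|\le r\}$ embed topologically into the sum of the spaces $E(\eta\times C_{r'})$ and $E(\eta\times C_r)$, for the Shilov points $\eta$ of $V$. So spectral radii of differential operators are bounded by those on these fibres. The spectral radius of an $\mathcal O(V)$-linear operator can only decrease under base change of $V$.

*Convexity.* For an $\mathcal O(S)$-linear differential operator $P$, the function $\log\rho(P)$ on the tori $S\times C_{r_1}\times\dots\times C_{r_k}$ is convex in the $\log r_i$. To see this, write $E$ as a summand of a free module with basis $e_i$. Then the operator norm of $P^l$ is the supremum of the log-convex functions $|P^l(x^Ie_i)|_r/r^I$.

### 4.1. Bases on circles

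Let $L$ be any complete extension of $K$, and let $r\in|L^\times|$. Put $B=\mathcal O(C_r)$, and let $F$ be the completion of its fraction field for the Gauss norm. Let $M$ be a finite free $B$-module with connection.

**Lemma 4.1.** *Every free $F^\circ$-lattice in $M_F$ has a basis which is a $B$-basis of $M$.*

*Proof.* Assume $r=1$. Approximating and clearing denominators of norm one, we find a basis $m_i$ of the lattice inside $M$. Choose it so that $M'=\bigoplus Bm_i$ has minimal $L$-codimension in $M$.

If $M'\ne M$, Weierstrass division gives an element $m=\sum(c_i/P)m_i$ of $M\setminus M'$. Here $P$ is a polynomial of norm one with all roots on the circle, and $\deg c_i<\deg P$. After scaling and reordering, $|c_1|=\max|c_i|=1$. Replacing $m_1$ by $m$ gives another basis of the lattice. It has smaller codimension, since $c_1$ has fewer zeros than $P$. ∎

We call a basis of $M_F$ *expanding* if the matrix $A$ of $\nabla_\theta$ is invertible with $|A^{-1}|<1$.

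**Lemma 4.2.** *(i) Let $T=g\nabla_\theta$ with $g\in F^\circ$. The characteristic polynomials of any two matrices of $T$ of norm at most one differ by at most $|g|$.*

*(ii) The number $|\det A|$ is the same for all expanding bases.*

*Proof.* Since $|F^\times|=|L^\times|$, every change of basis is a product $k_1dk_2$, with $k_i\in\operatorname{GL}_n(F^\circ)$ and $d$ a diagonal matrix over $L$. The change $d$ conjugates the matrix. A change $k_i$ conjugates it and adds a term of norm at most $|g|$ in (i), or at most one in (ii). The changes $k_i$ therefore preserve the hypotheses. They alter the characteristic polynomial by at most $|g|$ in (i), and preserve $|\det A|$ in (ii). ∎

We will also *spread out* bases. A basis over $z\times C_r$ can be approximated by sections over a neighbourhood of this fibre, either in the direction of $z\in V$ or in the direction of $r$. By compactness, these sections form a basis on a smaller product neighbourhood, and strict inequalities persist.

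### 4.2. The leading polynomial

Let $T=gx^s\nabla_\theta$, where $s\ge1$ is an integer and $g\in\mathcal O(V)^\circ$. Assume that
$$\rho\big(T\mid E(V\times C_r)\big)\le C\qquad\text{for all }0<r\le1.\tag{4.1}$$

**Proposition 4.3.** *There is a unique monic $Q\in\mathcal O(V)[t]$ of degree $n$ with the following property. Let $z$ be a point of $V$ with values in a complete field. Take a basis at the Gauss point of $z\times C_r$ in which $T$ has a matrix of norm at most $C'$. Then the characteristic polynomial of this matrix is $Q(z)+O(r)$.*

*Moreover, $Q=O(1)$ and $\rho(Q(T)\mid E(V\times C_r))=O(r)$. All implied constants depend only on $C$, $C'$ and $n$.*

*Proof.* Multiplying $T$ by a constant, we may assume that $C,|g|\le|\pi|^4$ and $C'\le1$.

First fix $z$, with field $L$, and let $r\in|L^\times|$. Starting from a basis $e_i$ over $C_r$, let $\Lambda$ be the $F^\circ$-span of all $(\pi^{-3}T)^ke_i$. It is bounded and stable under $\pi^{-3}T$. Choose $n$ elements of $\Lambda$ whose determinant is within a factor $|\pi|$ of the supremum. By Cramer's rule their span contains $\pi\Lambda$, so they form a basis in which $T$ has a matrix of norm less than one. By Lemma 4.1, we can take it to be a basis over $C_r$.

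Extend $L$ so that its value group is $\mathbb R_{>0}$, and spread out these bases. We obtain a cover of $(0,1]$ by intervals $I$, with characteristic polynomials $\chi_I$ on the corresponding annuli. They satisfy $|\chi_I|_r\le1$, and Lemma 4.2 gives $|\chi_I-\chi_J|_r\le r$ for $r\in I\cap J$.

Write a coefficient of $\chi_I$ as $\sum_ka_{k,I}x^k$. Then $|a_{k,I}-a_{k,J}|\le r^{1-k}$ on overlaps. Fix $r\in I$, and distinguish three cases:

* For $k\ge1$, a chain of intervals from $r$ to $1$ gives $|a_{k,I}|\le r^{1-k}$.
* For $k\le-1$, a chain towards $0$ gives the same bound, since $|a_{k,J}|\le r'^{-k}$ for $r'\in J$.
* For $k=0$, the $a_{0,J}$ converge as $J$ approaches $0$, to a limit within $r$ of $a_{0,I}$.

Thus there is a constant polynomial $Q_z$ with $|\chi_I-Q_z|_r\le r$. By Lemma 4.2, the same estimate holds for every basis as in the statement. The Cayley–Hamilton theorem shows that $Q_z(T)$ has operator norm at most $r$ in the bases just constructed.

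Now fix $r\in|K^\times|$, and spread out the bases in the direction of $V$. The constant Laurent terms of the characteristic polynomials are analytic on the members of a finite affinoid cover, and are within $r$ of $Q_z$ at every point. By Bartenwerfer's theorem [Bt], $H^1(V,\mathcal O^\circ)$ is killed by a power of $\pi$. Hence $z\mapsto Q_z$ is a uniform limit of elements of $\mathcal O(V)[t]$, so it belongs to $\mathcal O(V)[t]$. The bound on $\rho(Q(T))$ follows from the maximum principle. ∎

**Proposition 4.4.** *Suppose that $Q=Q_1Q_2$ with $Q_i$ monic, and that $aQ_1+bQ_2=1$ in $\mathcal O(V)[t]$. Then, on $V\times\{0<|x|\le\epsilon\}$, the connection $E$ is a direct sum of connections of ranks $\deg Q_1$ and $\deg Q_2$. The radius $\epsilon$ depends only on $C$ and on the degrees and norms of $Q_i,a,b$. The decomposition commutes with restriction of $V$.*

*Proof.* Put $u=(bQ_2)(T)$ and $w=u^2-u=-(abQ)(T)$. On every closed annulus of outer radius $r$ we have $\rho(w)=O(r)$. The iteration $u\mapsto3u^2-2u^3$ replaces $w$ by $w^2(4w-3)$. So for small $r$ it converges to an idempotent $e$ which commutes with $T$ and with restrictions.

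We check that $e$ is $\mathcal O$-linear. It suffices to do so on the fibres $z\times C_r$, with the norm given by a basis from the previous proof. There $e-u=O(r)$. Hence $Q_1(T)e$ and $(1-e)Q_2(T)$ are $O(r)$. Write
$$a(t)Q_1(t)+b(t)Q_2(t')=1+(t-t')G(t,t'),$$
and let $t,t'$ act as left and right multiplication by $T$. For small $r$, we get $|h|\le C''|[T,h]|$ for every operator $h$ with $h=eh(1-e)$.

Apply this repeatedly to $h=ef(1-e)$, where $f$ is a function. Each commutator replaces $f$ by $gx^s\theta f$, and so gains a factor $r$. Hence $ef(1-e)=0$ for small $r$. Similarly $(1-e)fe=0$, so $e$ is $\mathcal O$-linear.

The trace of $e$ is $\deg Q_1+O(r)$, so its rank is $\deg Q_1$ for small $r$. Finally, $e$ commutes with $\nabla_\theta$. If $\partial$ is a derivation of $V$, then $\nabla_\partial(e)$ is an $\mathcal O$-linear endomorphism commuting with $\nabla_\theta$, and hence with $e$. Differentiating $e^2=e$ now gives $\nabla_\partial(e)=0$. ∎

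## 5. Connections on the punctured disc

Fix a six-functor theory $\mathcal H$ and a complete discretely valued extension $L/K$. We call a connection $E$ on $\Delta^*$, over a finite extension of $L$, *allowed* if $j_*E\in\mathcal H$. The goal of this chapter is to show that allowed connections are meromorphic.

By (T1) and (T2), allowed connections are stable under duals, tensor products, kernels and summands. They are also stable under pullback along maps of punctured discs which extend to the discs, and under direct image along $x\mapsto x^m$. Every $e^\phi$ with $\phi$ meromorphic is allowed on a small disc, being trivial or the pullback of $e^{1/x}$ along $1/\phi$.

It follows that
$$\Sigma_L=\{\lambda\in\overline L:\ \mathcal Ox^\lambda\text{ is allowed}\}$$
is a Galois-stable $\mathbb Q$-vector space containing $\mathbb Q$. By [BB, Theorem 5.2], it is an exponent group.

By Lazard's theorem, vector bundles on $\Delta^*$ are free. We will use the following description of functionals.

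**Lemma 5.1.** *Let $r<r_0$. Let $\ell$ be a functional on $E(\Delta^*)$ which kills the image of $\nabla_{\partial_x}$. Assume that $\ell$ is continuous for the norm of $\{r_0\le|x|\le1\}$, and also for the norm of a closed annulus of outer radius $r$. Then $\ell=\operatorname{Res}\langle u,-\rangle dx$ for a unique horizontal section $u$ of $E^\vee$ on $\{r<|x|<r_0\}$. The same holds with parameters in an affinoid and values in a finite module over it.*

*Proof.* Let $e_i$ be a basis and $c_{k,i}=\ell(x^ke_i)$. These are $O(r^k)$ for $k\ge0$, and $O(r_0^k)$ for $k<0$. So $u=\sum c_{k,i}x^{-k-1}e_i^\vee$ converges on the stated annulus. Integration by parts shows that it is horizontal. ∎

**Theorem 5.2.** *Every allowed connection $E$ is meromorphic with exponents in $\Sigma_L$.*

*Proof.* **Step 1: the spectral radius of $\nabla_\theta$ on $C_r$ grows at most polynomially in $1/r$.**

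Let $L_1$ be the Gauss completion of $L(c)$, and let $G=E\otimes e^{c/x}$ over $L_1$. Then $j_*G$ is coadmissible. Choose a complete extension $L'/L$ with value group $\mathbb R_{>0}$, and let $L_1'$ be the Gauss completion of $L'(c)$.

We claim that $G$ has an expanding basis over $L'_1$ at the Gauss point of each $C_r$ with $r<1$. Choose a cyclic vector $v$ of $E$ over $L'$, killed by $\sum a_i\theta^i$. In $G$ it is killed by $\sum a_i(\theta+c/x)^i=\sum b_i\theta^i$. Put $\alpha=\max|a_i|r^{-i}$. Then $|b_i|\le\alpha r^i$, and $|b_0|=\alpha$ because $c$ is generic. For a constant $\beta$ with $|\beta|=1/r$, the basis $(\nabla_\theta/\beta)^iv$ has $|A^{-1}|\le r$. This proves the claim.

In particular, $\nabla_\theta$ is injective with closed image on $G(C_r)$, and $G^\vee$ has no horizontal sections on annuli. We next show that $\nabla_\theta$ is surjective for small $r$.

Write $M=G(\Delta^*)=\varprojlim M_l$, where $M_l$ is finite over $D_l=L_1\langle x,\pi^l\partial\rangle$. Since $D_l/\partial D_l=L_1\langle x\rangle$ for every $l$, the maps $M_l/\partial M_l\to M_0/\partial M_0$ are bijective. By the open mapping theorem, every continuous functional on $M$ killing $\partial M$ factors continuously through $M_0$. It is therefore continuous for the norm of one fixed annulus $\{r_0\le|x|\le1\}$. For $r<r_0$, Lemma 5.1 shows that no non-zero continuous functional on $G(C_r)$ kills the image of $\partial$. By the Hahn–Banach theorem, $\nabla_\theta$ is bijective on $G(C_r)$.

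Now work over $L_1'$, and use Lemma 4.1 to choose an expanding basis over $C_r$. Since $|\theta\nabla_\theta^{-1}|<1$, the matrix $A=(1-\theta\nabla_\theta^{-1})\nabla_\theta$ is invertible over $C_r$. After spreading out, $\det A$ is a unit on an annulus around $C_r$.

By Lemma 4.2(ii), $\log|\det A|_r$ is thus a well-defined and locally affine function of $\log r$ on $(0,r_0)$. Hence it is affine. As $|A|\le|\det A|$ and $|c/x|=1/r$, the desired bound for $E$ follows.

**Step 2: reduction to bounded spectral radius.**

By [Ke1, Theorem 11.3.2], $\log\max(1,\rho(\nabla_\theta))$ is convex and piecewise affine in $\log r$, with slopes in $\frac1{n!}\mathbb Z$. By Step 1, $\max(1,\rho(\nabla_\theta))$ is therefore a constant times $r^{-s}$ for small $r$, with $s\ge0$.

Suppose that $s$ is a positive integer. Then Proposition 4.3 applies to $T=x^s\nabla_\theta$. Its polynomial $Q$ is not $t^n$, because $\rho(T)$ is constant while $\rho(Q(T))=O(r)$.

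In rank one, $s$ is an integer, and twisting by a suitable $e^{ax^{-s}}$ lowers it. So in general we can twist $E$ by some $e^\phi$ until $\det E$ has $s=0$. Pass to a Kummer cover on which the number $s$ of $E$ is an integer. If $s>0$, the roots of $Q$ are not all zero and have sum zero. Hence $E$ splits by Proposition 4.4, after a finite field extension.

By induction on the rank and Lemma 2.2, we may now assume that $\rho(\nabla_\theta)$ is bounded.

**Step 3: near the origin, $E\cong q^*E$ for some $q$ with $0<|q|<1$.**

Let $Y=\{|\pi|\le|y|\le1\}$, and define $\operatorname{pr},\mu:\Delta\times Y\to\Delta$ by $x$ and $xy$. Put $H=\mathcal Hom(\operatorname{pr}^*E,\mu^*E)$. Since $\rho(\nabla_\theta)$ is bounded, the Taylor series $\sum_k\binom{\nabla_\theta}k(y-1)^k$ converges on $\Delta^*\times Y_1$, for a small disc $Y_1$ around $1$. It yields a horizontal section $u_1$ of $H$ which is an isomorphism.

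Let $i$ be the inclusion of $\{x=0\}$. The cone of the natural map $\mathbb Dj_*H\to j_*H^\vee$ is supported there. So its $H^0$ is $i_+N$, with $N\in\mathcal H(Y)$. By (T3), $N$ is a connection on a connected affinoid $Y'\subset Y$ obtained by removing finitely many small discs. We take these so small that $Y'$ meets both $Y_1$ and $\{|y|<1\}$.

Over $Y'$, consider the composite
$$\ell:j_*H^\vee\to i_+N\to i_+N/\partial_x(i_+N)=N.$$
It is defined and continuous on the sections over $\{0<|x|\le\epsilon\}\times Y'$, for every $\epsilon$. By Lemma 5.1, it is the residue pairing with a section $u$ of $H\otimes N$ on $\{0<|x|<r_0\}\times Y'$, which is horizontal in the $x$-direction.

Over $Y_1\cap Y'$, pairing with $u_1$ defines a morphism $j_*H^\vee\to j_*\mathcal O\to i_+\mathcal O$. By biduality,
$$\operatorname{Hom}(\mathbb Dj_*H,i_+\mathcal O)=\operatorname{Hom}(\mathbb Di_+\mathcal O,j_*H)=0.$$
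So this morphism factors through $i_+\nu$, for some $\nu:N\to\mathcal O$. Taking residues gives $u_1=\nu(u)$.

Hence $\det u$, viewed as a polynomial function on the total space of $N^\vee$, is not identically zero. As $Y'$ is connected, it is non-zero over some classical point $q\in Y'$ with $|q|<1$. We obtain a horizontal map $E\to q^*E$ near the origin with non-zero determinant. It is an isomorphism.

**Step 4: conclusion.**

The connection $E$ now descends to the Tate curve $\mathbb G_m/q^{\mathbb Z}$. Its Harder–Narasimhan filtration is horizontal, since $\Omega^1$ is trivial, and bundles with connection have degree zero. So the underlying bundle is semistable of degree zero. By Atiyah's classification [At], after a finite field extension it is given by a constant factor of automorphy $\Gamma$.

Multiplying basis vectors by powers of $x$, we arrange that the eigenvalues of $\Gamma$ have absolute value in $(|q|,1]$. The matrix $\sum A_kx^k$ of $\nabla_\theta$ satisfies $q^kA_k=\Gamma A_k\Gamma^{-1}$, so $A_k=0$ for $k\ne0$. Thus $E$ is meromorphic, with constant matrix $A_0$.

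If $\lambda$ is an eigenvalue of $A_0$, the kernel of the horizontal endomorphism $A_0-\lambda$ is allowed, and is a sum of copies of $\mathcal Ox^\lambda$. Hence $\lambda\in\Sigma_L$. ∎

## 6. The curve criterion

Let $(X,Z)$ be a pair, and let $E$ satisfy $(*)$. This condition passes to pullbacks, determinants and twists by exponentials, and to summands by Lemma 2.2. We attach to $E$ a divisor and a system of leading terms, and remove their common zeros in codimension two by blowing up. The remaining locus has codimension three, and we extend across it directly.

Put $h=n!$. We compute on the covers $x_i\mapsto x_i^h$ of the charts, but measure pole orders in the original coordinates.

### 6.1. Slopes and leading terms

Consider a chart $V\times\Delta$ and a Shilov point $\eta$ of $V$. By $(*)$, the connection on $\eta\times\Delta^*$ has a normal form (2.2). The pole order $s_\eta\in\frac1h\mathbb Z$ of $\Phi$ is its *slope*.

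**Lemma 6.1.** *In the basis* (2.2), *every derivation $\partial$ of $V$ acts by $\partial+\partial\Phi+B$, where $B$ is independent of $x$. The eigenvalues of $A$ are algebraic over $K$.*

*Proof.* Define $B$ by this formula. Integrability gives $\theta B+[\theta\Phi+A,B]=\partial A$. The blocks of $B$ between different $\phi_i$ vanish, as in Lemma 2.1. In a diagonal block we have $(m+\operatorname{ad}A)B_m=0$ for $m\ne0$, so $B_m=0$.

Hence $\partial A=[A,B]$, and the characteristic polynomial of $A$ is killed by every $\partial$. The residue field at $\eta$ is finite over a Gauss field, whose constants are $K$. So its constants are algebraic over $K$. ∎

**Proposition 6.2.** *For each component $D$ of $Z$, the slope has the same value $s_D$ at the Shilov points of all charts along $D$. Put $R=\sum s_DD$. If $s_D>0$, write*
$$\prod_i\big(t-(x^{s_D}\theta\phi_i)|_{x=0}\big)=t^n+c_1t^{n-1}+\dots+c_n.$$
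*Then the expressions $c_j^{h/j}x^{-hs_D}$ define sections $a_{D,j}$ of $\mathcal O(hR)|_D$, not all zero.*

*Proof.* Take a chart $V\times\Delta$ with $V$ connected, and let $s$ be the largest slope at its Shilov points. By the maximum principle, $x^s\nabla_\theta$ satisfies (4.1). Hence the slope is at most $s$ at the Shilov points of every affinoid subdomain. If $s>0$, Proposition 4.3 shows that the displayed polynomials are the values of one $Q\in\mathcal O(V)[t]$, different from $t^n$. A non-zero function vanishes at none of these points, so the slope is always $s$.

Two charts can be compared near a classical point of $D$. There we may assume that their coordinates satisfy $x'=ux$, where $|u|=1$ and $u$ has an $h$-th root. For small $r$, the two charts have the same Gauss points over $\eta\times C_r$. Moreover, $\theta'-\theta$ is $x$ times a logarithmic vector field.

By Lemma 6.1, there is a lattice on $\eta\times\Delta$ stable under $x^s\nabla_v$ for all logarithmic fields $v$. Summing its Galois conjugates, we may take it to be defined over the residue field of $\eta$. In a basis of this lattice, the matrix of $x'^s\nabla_{\theta'}$ is $u^s$ times that of $x^s\nabla_\theta$, up to an error tending to zero with $r$. Thus the second slope is at most $s$, and by symmetry the slopes agree. Proposition 4.3 then shows that the sections agree.

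Next take a chart $S\times\Delta_x\times\Delta_y$, with slopes $s_1$ along $D=\{x=0\}$ and $s_2$ along $\{y=0\}$. By Lemma 6.1, $\rho(\nabla_{x\partial_x})$ is $O(r_1^{-s_1})$ on the tori with radii $(r_1,1)$, and $O(r_2^{-s_2})$ on those with radii $(1,r_2)$. By convexity,
$$\rho\big(x^{s_1}y^{s_2}\nabla_{x\partial_x}\big)\le C\quad\text{on all tori }S\times C_{r_1}\times C_{r_2}.\tag{6.1}$$
So the polynomial $Q$ of this operator has bounded coefficients on $S\times\Delta_y^*$, and extends across $y=0$. This says that the $a_{D,j}$ are holomorphic sections there. They extend across the triple points, which have codimension two in $D$. ∎

### 6.2. Local meromorphy

**Lemma 6.3.** *In a chart with $k\le2$ on which $R=0$, the connection $E$ has a non-Liouville meromorphic extension.*

*Proof.* We treat $k=2$, with coordinates $x,y$, assuming the case $k=1$. The latter is the same argument with $y$ omitted. We may work on the Kummer cover and extend $K$ finitely.

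At the Shilov points of $S\times\{|y|=1\}$ we have $\nabla_\theta=\theta+A$. The eigenvalues at all these points lie in one exponent group, by $(*)$, and in $K$, by Lemma 6.1. After multiplying basis vectors by powers of $x$, they lie in one finite set $\{\lambda_i\}$ without non-zero integer differences. Put $b(t)=\prod_i(t-\lambda_i)^n$.

Let $P_l$ be the polynomial of least degree with
$$P_l\equiv1\bmod b(t),\qquad P_l\equiv0\bmod b(t-m)\quad(0<|m|\le l).$$
Its degree is $O(l)$. Inverting $\prod_mb(t-m)$ modulo each $(t-\lambda_i)^n$ and using (2.1), we see that its coefficients are bounded by $C^l$.

Let $v$ be a global section of $E$. On the Shilov fibres above, the normal forms are valid for $|x|\le r_0$, and we write $v=\sum x^mv_m$. Then
$$P_l(\nabla_\theta)v-v_0=\sum_{|m|>l}x^mP_l(m+A)v_m.$$
The coefficients $v_m$ decay faster than exponentially as $m\to-\infty$. Hence the differences $\delta_l=(P_{l+1}-P_l)(\nabla_\theta)v$ are $O((C_1r/r_0)^l)$ on the torus with radii $(r,1)$, for $r\le r_0$. By (6.1), they are $O(C_2^l)$ on the torus with radii $(1,r_2)$. Here $C_1$ and $C_2$ do not depend on the radii.

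Log-convexity of the norms gives
$$|\delta_l|_{(r,r_2)}=O\big((C_1C_2r^2/r_0)^{l/2}\big).$$
Therefore $P_l(\nabla_\theta)v$ converges on $S\times\{0<|x|\le\epsilon\}\times\Delta_y^*$, for an $\epsilon$ independent of $v$. The limit equals $v_0$ on the Shilov fibres, so it is killed by $b(\nabla_\theta)$.

For $V=S\times\{r_2\le|y|\le1\}$, let $N(V)$ be the kernel of $b(\nabla_\theta)$ on $E(V\times\{0<|x|\le\epsilon\})$. It is stable under all the logarithmic derivations. On closed annuli it therefore generates a horizontal subbundle of $E$. This subbundle is $E$, since the vectors $v_0$ span on the Shilov fibres.

Choose a small $x_0\in K^\times$, and let $E_0=E|_{x=x_0}$. Evaluation $N(V)\to E_0(V)$ is surjective, because $N(V)$ generates $E$. It is injective, because elements of $N(V)$ are constant vectors on the Shilov fibres. Thus $E$ is the pullback of $E_0$, with $\nabla_\theta=\theta+\Theta$ for a horizontal endomorphism $\Theta$ of $E_0$ killed by $b$.

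The connection $E_0$ satisfies $(*)$. It has slope zero, because its spectral radius is bounded by base change. By the case $k=1$ it is meromorphic, and $\Theta$ is meromorphic by Lemma 2.2. This gives the required extension. ∎

From now on, $X$ is projective over an affinoid, and we view it as a scheme by GAGA. We call a point of the support $|R|$ *bad* if all the $a_{D,j}$ vanish at it, for every component $D$ of $|R|$ containing it. The bad set is constructible and has codimension at least two.

**Lemma 6.4.** *Assume that Theorem C, with a non-Liouville extension, holds in ranks less than $n$. Then $E$ has a non-Liouville meromorphic extension away from the triple points, the closure of the bad set, and the components along which $\det E$ has positive slope.*

*Proof.* Outside $|R|$, use Lemma 6.3. Near any other point under consideration, we can choose a chart with $k\le2$ and $D=\{x=0\}$ such that some $a_{D,j}$ is a unit along $S\times\{0\}$.

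Let $Q$ be the polynomial of the operator in (6.1). Its roots have sum zero, because $\det E$ has slope zero. So $Q$ has at least two distinct roots at each point of $S\times\{0\}$. Étale locally on $S$, it factors into coprime monic polynomials of positive degree. By Hensel's lemma, this factorization extends to a small disc in $y$.

Apply Proposition 4.4 to the products of $S$ with the closed annuli in this disc. By (6.1), the resulting radius in $x$ is uniform. Hence $E$ splits on a smaller chart into two connections of smaller rank. Both have non-Liouville meromorphic extensions. Their exponents lie in a common exponent group, by $(*)$ and uniqueness. We conclude by Lemma 2.2. ∎

### 6.3. Blowing up

Let $X$ be affinoid. We blow up points of codimension two, first on $X$ and then in the fibres over them. Each time we blow up the closure of the point, and resolve singularities without changing anything over the points of codimension at most two of $X$.

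For such a point $\xi$ and a component $D\ni\xi$ of $|R|$, define
$$\mu_D(\xi)=\tfrac1h\min_j\operatorname{ord}_\xi(a_{D,j})\in\tfrac1h\mathbb N.$$
Let $\beta$ be the blow-up at $\xi$, with exceptional divisor $F$. Write the new divisor as $R'=\beta^*R-mF$.

The sections on the strict transform $D'$ agree generically with those on $D$. So at the point $\xi'\in D'$ over $\xi$ we have
$$0\le\mu_{D'}(\xi')=\mu_D(\xi)-m.\tag{6.2}$$
If $s_F>0$, the $a_{F,j}$ are sections of a line bundle of degree $hm$ on the projective line over $\xi$, and they are not all zero. Hence, at every closed point $\xi'$ of this line,
$$0\le\mu_F(\xi')\le m.\tag{6.3}$$
In particular $m\ge0$, which is also clear if $s_F=0$. Applied to $\det E$, this shows that having slope zero along all components is preserved by these blow-ups.

**Proposition 6.5.** *After finitely many such blow-ups, no bad point lies over a point of codimension at most two of $X$.*

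*Proof.* At each stage there are finitely many such bad points. By König's lemma, it suffices to exclude an infinite sequence of bad points $\xi_l$, where $\xi_{l+1}$ lies on the exceptional divisor $F_l$ over $\xi_l$. Let $m_l$ be the corresponding multiplicities.

We have $m_l>0$. Otherwise $s_{F_l}>0$, and (6.3) would show that $\xi_{l+1}$ is not bad.

Let $\nu_l$ be the largest of the numbers $\mu_D(\xi_l)$. By (6.2) and (6.3), we have $\nu_{l+1}\le\max(\nu_l-m_l,m_l)\le\nu_l$. So $\nu_l$ is eventually a constant $\nu>0$.

From then on, $m_l=\nu$. Hence (6.2) gives $\mu_{D'}=0$ for every component $D$ of $|R|$ through $\xi_l$. Since $\xi_{l+1}$ is bad, the only component of the new divisor $R$ through it is $F_l$. It follows that $s_{F_{l+1}}=s_{F_l}-\nu$ for all large $l$. This is impossible, as slopes are non-negative. ∎

### 6.4. Extension in codimension three

We use the Remmert–Stein theorem for rigid spaces [Lü] in the following form. On a smooth space, a hypersurface in the complement of a closed analytic subset of codimension at least two has analytic closure. We also use that sections of reflexive sheaves extend across such subsets.

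**Proposition 6.6.** *Let $W\subset Z$ be closed analytic, of codimension at least three in $X$. Every meromorphic extension of $E$ over $X\setminus W$ extends to $X$.*

*Proof.* Let $\mathcal L$ be its canonical lattice. In a chart, put $t=x_1$ and restrict to $|x_i-x_1|\le|\pi|$. We obtain $X=S\times\Delta_t$, where $Z$ is finite over $S$ and disjoint from $S\times C_1$.

Vector bundles on a circle over a field are free. By spreading out, we may assume that $E$ is free on $S\times C_1$, and that $S$ is connected. The image $W'$ of $W$ has codimension at least two in $S$. Put $S'=S\setminus W'$.

Glue $\mathcal L$ to the trivial bundle on $\{|t|\ge1\}$. This gives a reflexive sheaf $\mathcal V$ on $S'\times\mathbb P^1$. Choose a classical point $z\in S'$ over which $\mathcal V$ is locally free, and $l$ such that $\mathcal V_z(l)$ is globally generated with vanishing $H^1$. Let $\mathcal F$ be the direct image of $\mathcal V(l)$ on $S'$. It is coherent and torsion-free.

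Finitely many suitable Taylor coefficients at $t=\infty$ define a map $\alpha:\mathcal F\to\mathcal O_{S'}^q$ which is an isomorphism near $z$. Thus $\alpha$ is injective with torsion cokernel. By Remmert–Stein, the divisorial part of the support of the cokernel extends to $S$, and so has finitely many components. Hence some non-zero $g\in\mathcal O(S)$ kills the cokernel outside codimension two.

The elements $g\alpha^{-1}(e_i)$ give sections of $\mathcal L$ outside codimension two, and therefore on all of $X\setminus W$. Choose $\sigma_1,\dots,\sigma_n$ among them which are generically a basis. By Remmert–Stein again, there is a non-zero $d\in\mathcal O(X)$ vanishing on $Z$ and on the divisor of $\sigma_1\wedge\dots\wedge\sigma_n$.

In the basis $\sigma_i$, the connection matrices have poles of finite order along the finitely many components of $\{d=0\}$. So their entries lie in $\mathcal O(X)[1/d]$. They define a meromorphic connection on $X$ with poles along $\{d=0\}$. Its canonical lattice agrees with $\mathcal L$ in codimension one, and hence on $X\setminus W$ by reflexivity. This lattice gives the desired extension. Reflexive extensions are unique, so the local constructions glue. ∎

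**Theorem 6.7.** *Every connection satisfying $(*)$ has a unique non-Liouville meromorphic extension.*

*Proof.* We argue by induction on $n$, and may assume that $X$ is affinoid.

The divisor $R_{\det}$ of the rank one connection $\det E$ is integral. If $D$ is one of its components, the leading term along $D$ lifts to a global section $\psi$ of $\mathcal O(R_{\det})$. Twisting $E$ by $e^{c\psi}$, for a suitable $c\in\mathbb Q$, lowers the slope of $\det E$ along $D$ and raises no other slope. Repeating this, we may assume $R_{\det}=0$.

Take the modification provided by Proposition 6.5. The exceptional loci in Lemma 6.4 map into a closed subset $W\subset Z$ of codimension at least three. By Lemmas 6.4 and 2.2, $E$ has a non-Liouville meromorphic extension over $X\setminus W$. Proposition 6.6 completes the proof. ∎

## 7. Classification

We now combine the previous chapters. Let $\mathcal H$ be a six-functor theory, and let $\Sigma=\Sigma_K$ be the exponent group defined in Chapter 5.

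**Theorem 7.1.** *We have $\mathcal H(X)\subset\mathcal H_\Sigma(X)$ for every smooth $K$-space $X$.*

*Proof.* First let $(Y,Z)$ be a pair, projective over an affinoid, and let $E$ be a connection on $Y\setminus Z$ with $j_*E\in\mathcal H(Y)$. By (T2), the pullback of $E$ to any disc meeting $Z$ only at its origin is allowed. Theorem 5.2 shows that $E$ satisfies $(*)$. Let $\mathcal E$ be the extension given by Theorem 6.7. We claim that $\mathcal E\in\operatorname{Hol}_\Sigma(Y)$.

Choose a modification $(Y',Z')$ on which $\mathcal E$ has good formal structure. Theorem 6.7 also gives a non-Liouville extension on $Y'$. Its direct image is $\mathcal E$ by uniqueness, so it is the pullback of $\mathcal E$.

By (G2), this pullback has non-Liouville exponents on the transversal discs through smooth classical points of $Z'$. By Lemma 2.2 and Theorem 5.2, these exponents lie in $\Sigma$. The claim follows from (G2). Proposition 3.3 now gives $j_*E=\widehat{\mathcal E}$.

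For the general case, we may assume that $X$ is affinoid. Let $\mathcal M\in\mathcal H(X)$ vanish outside a closed analytic subset $W$. We argue by induction on $\dim W$.

Resolve the top-dimensional components of $W$, and apply (T3) to the inverse image of $\mathcal M$. We find a function $f$ and a projective map $g:Y\to W$, with $Y$ smooth, such that:

* $\dim(W\cap\{f=0\})<\dim W$;
* $g$ is an isomorphism over $W\cap\{f\ne0\}$;
* $Z=g^{-1}\{f=0\}$ is a strict normal crossings divisor;
* $g^!\mathcal M$ is a connection $E$ on $Y\setminus Z$.

By (T2), $j_*E\in\mathcal H(Y)$. So the first part provides $\mathcal E\in\operatorname{Hol}_\Sigma(Y)$. Put $N=g_+\mathcal E$. This is an object of $\operatorname{Hol}_\Sigma(X)$ on which $f$ is invertible.

By Kashiwara's equivalence, $\widehat N$ and $\mathcal M$ agree on $\{f\ne0\}$. If $j$ now denotes the inclusion of this open set, Proposition 3.3 gives $Rj_*j^{-1}\mathcal M=\widehat N$. The kernel and cokernel of $\mathcal M\to\widehat N$ lie in $\mathcal H(X)$ and vanish outside $W\cap\{f=0\}$. By induction they lie in $\mathcal H_\Sigma(X)$. Hence so does $\mathcal M$, by Theorem 3.4. ∎

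**Corollary 7.2.** *Every object of a six-functor theory is holonomic in the sense of* [Bo2]. *There are $\lambda,\mu\in\mathbb Z_p$ such that $j_*(\mathcal Ox^\lambda)$ and $j_*(\mathcal Ox^\mu)$ are holonomic on $\Delta$, but their tensor product is not. In particular, there is no largest six-functor theory.*

*Proof.* A $\mathcal C$-complex is holonomic if it remains a $\mathcal C$-complex under every finite sequence of dualities, smooth inverse images and local cohomology functors along divisors. Thus the first assertion follows from (T2).

Choose $\nu\in\mathbb Z_p$ which is not of positive type. By the Borel–Cantelli lemma, almost every element of $\mathbb Q_p$ is non-Liouville. Hence we can choose $\lambda\in\mathbb Z_p$ such that, for $\mu=\nu-\lambda$, both $\mathbb Q+\mathbb Q\lambda$ and $\mathbb Q+\mathbb Q\mu$ are exponent groups.

By Theorem 3.4, each of the two modules lies in a six-functor theory, so both are holonomic. Applying $Rj_*j^{-1}$ to their tensor product gives $j_*(\mathcal Ox^\nu)$, which is not coadmissible by [BB, Theorem 5.2]. Therefore the tensor product is not holonomic, and no six-functor theory contains both modules. ∎

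## References

[ABW] K. Ardakov, A. Bode, S. Wadsley, *D̂-modules on rigid analytic spaces III: weak holonomicity and operations*, Compos. Math. 157 (2021).

[At] M. Atiyah, *Vector bundles over an elliptic curve*, Proc. London Math. Soc. 7 (1957).

[AW] K. Ardakov, S. Wadsley, *D̂-modules on rigid analytic spaces I*, J. Reine Angew. Math. 747 (2019).

[Ba] F. Baldassarri, *Differential modules and singular points of p-adic differential equations*, Adv. Math. 44 (1982).

[BB] T. Bitoun, A. Bode, *Extending meromorphic connections to coadmissible D-cap-modules*, arXiv:1812.05000.

[Bo1] A. Bode, *Six operations for D-cap-modules on rigid analytic spaces*, arXiv:2110.09398.

[Bo2] A. Bode, *Holonomic D-cap-modules on rigid analytic spaces*, arXiv:2512.08838.

[Bt] W. Bartenwerfer, *Die erste "metrische" Kohomologiegruppe glatter affinoider Räume*, Indag. Math. 40 (1978).

[BW] A. Bode, F. Wiersig, *Gauss–Manin connections extend to holonomic coadmissible D-cap-modules*, arXiv:2609.34312.

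[HTT] R. Hotta, K. Takeuchi, T. Tanisaki, *D-modules, perverse sheaves, and representation theory*, Birkhäuser, 2008.

[Ka] K. Kato, *Class field theory, D-modules, and ramification on higher dimensional schemes I*, Amer. J. Math. 116 (1994).

[Ke1] K. Kedlaya, *p-adic differential equations*, Cambridge University Press, 2010.

[Ke2] K. Kedlaya, *Good formal structures for flat meromorphic connections II, III*, arXiv:1001.0544 and arXiv:1308.5259.

[Ke3] K. Kedlaya, *Semistable reduction for overconvergent F-isocrystals I*, Compos. Math. 143 (2007).

[Ki] R. Kiehl, *Die de Rham Kohomologie algebraischer Mannigfaltigkeiten über einem bewerteten Körper*, Publ. Math. IHÉS 33 (1967).

[KK] M. Kashiwara, T. Kawai, *On holonomic systems of microdifferential equations III*, Publ. RIMS 17 (1981).

[Lü] W. Lütkebohmert, *Der Satz von Remmert–Stein in der nichtarchimedischen Funktionentheorie*, Math. Z. 139 (1974).

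[Ma] B. Malgrange, *Connexions méromorphes II: le réseau canonique*, Invent. Math. 124 (1996).

[MN] Z. Mebkhout, L. Narváez-Macarro, *La théorie du polynôme de Bernstein–Sato pour les algèbres de Tate et de Dwork–Monsky–Washnitzer*, Ann. Sci. École Norm. Sup. 24 (1991).

[PV] F. Peña Vázquez, *Hochschild (co)-homology of D-modules on rigid analytic spaces II*, arXiv preprint, 2025.

[Re] J. Reichardt, *On D-cap-modules of finite length on rigid analytic spaces*, arXiv:2604.24173.

[SA] A. Sarrazola-Alzate, *Analytic kernel convolution and braid actions on rigid-analytic flag varieties*, arXiv:2612.47439.

[Si] Y.-T. Siu, *Techniques of extension of analytic objects*, Marcel Dekker, 1974.
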